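\documentclass[a4paper,runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\cc}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\Viol}{\textsc{Viol}}

\begin{document}

\title{Separating Monotone NC from $\cc{mP}\cap\cc{NC}$ through Affine Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that a Boolean function can have monotone circuits of polynomial size
and general circuits of logarithmic depth, and still require monotone circuits
of super-polylogarithmic depth. Hence $\cc{mNC}$ is a proper subclass of
$\cc{mP}\cap\cc{NC}$. The function evaluates a network of affine maps given by
partial tables. The lower bound comes from an adversary in the
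Karchmer--Wigderson game who keeps moving the conflict between the two inputs
to another level of the network. As an application we obtain a Datalog query in
$\cc{NL}$ such that no equivalent Datalog program has the polynomial fringe
property or converges in polylogarithmically many rounds.
\end{abstract}

\section{Introduction}

We show that the inclusion $\cc{mNC}\subseteq\cc{mP}\cap\cc{NC}$ is proper. It
expresses that a function with small and shallow monotone circuits has small
monotone circuits and has shallow general circuits. Neither of these two
necessary conditions is sufficient alone. There are monotone functions in
$\cc{NC}$ that need large monotone depth, but these also need large monotone
size \cite{gkrs,matching}. There are functions in $\cc{mP}$ that need large
monotone depth, but these are not known to be in $\cc{NC}$ \cite{rm,gp}. To our
knowledge it has been open whether the two conditions together are sufficient,
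and all monotone depth lower bounds for functions in $\cc{mP}\cap\cc{NC}$ have
been polylogarithmic. We give a function in $\cc{mP}\cap\cc{NC}^1$ whose
monotone depth is $(\log n)^{\Omega(\log\log n/\log\log\log n)}$.

In databases, the question concerns the parallel evaluation of Horn rules. The
classical sufficient condition for a Datalog query to be in $\cc{NC}$ is the
polynomial fringe property of Ullman and Van Gelder \cite{uvg}. One may hope
that every Datalog query in $\cc{NC}$ can be reformulated as a program with
this property, or at least as one whose bottom-up evaluation takes
polylogarithmically many rounds. We refute both, even for queries in $\cc{NL}$.

Our function is a restriction of the generation problem of Raz and McKenzie
\cite{rm}. Each node of a layered network has a partial table, and values are
propagated upwards through the tables. We require each table to be part of an
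affine map. Propagation is still a monotone computation, and linear algebra now
obtains its result in small depth. The price is that the tables are functional,
whereas the known lower bounds use negative instances whose tables offer many
outputs for most arguments.

We therefore argue directly. One player holds values for all nodes, the other
holds affine maps for all nodes, and they have to find a node where the two
conflict. Our adversary keeps all conflicts on a single level. As long as both
inputs have enough entropy outside a small set of nodes, he can pair them anew
so that the conflicts move to a lower level. To recover this entropy condition
he lets the players announce where it fails. The announcement is itself
communication, which he handles by the same strategy on a smaller scale.

\paragraph{Structure of the Paper.}
Section~\ref{sec-prelim} fixes notation and two standard tools.
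Section~\ref{sec-main} defines the function and proves the separation, and
Sect.~\ref{sec-datalog} applies it to Datalog. The re-pairing operation that
both rest on is established in Sect.~\ref{sec-convert}. Earlier work and
remaining questions are the subject of Sect.~\ref{sec-conclusion}. The circuit
upper bounds are verified in App.~\ref{app-upper}.

\section{Notation and Preliminaries}
\label{sec-prelim}

\subsection{Notation}

Logarithms are to base~2. Circuits have fan-in two, and \emph{monotone}
circuits use only $\land$, $\lor$ and constants. The class $\cc{mP}$ consists
of the function families with monotone circuits of polynomial size. For
$\cc{mNC}$ these circuits must also have polylogarithmic depth. The classes
$\cc{NC}$ and $\cc{NC}^1$ allow negation and require polynomial size with
polylogarithmic and logarithmic depth, respectively.

All distributions are on finite sets, and $P\le cP'$ is meant pointwise. The
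restriction of a tuple $a$ to an index set $U$ is written $a_U$. If $a$ is in
the support of $P$ and $U\subseteq U'$, we write
\[
P(a;U'\mid U)\;=\;\Pr_{a'\sim P}\,[\,a'_{U'}=a_{U'}\mid a'_U=a_U\,].
\]

\subsection{Protocols and Expanders}
\label{sec-tools}

We consider deterministic two-party protocols. The input pairs that reach a
given vertex of the protocol tree form a \emph{rectangle}, a product of a set
of Alice's inputs with a set of Bob's inputs. A monotone circuit of depth $D$
for $f$ yields a protocol with $D$ bits that, given $x\in f^{-1}(1)$ to Alice
and $x'\in f^{-1}(0)$ to Bob, finds a variable that is 1 in $x$ and 0 in $x'$
\cite{kw}.

There is a constant $d$ such that for every square number $W$ one can construct
in space $O(\log W)$ a $d$-regular multigraph on $W$ vertices in which every
set $S$ of at most $W/24$ vertices has at least $12|S|$ neighbors. A constant
power of the Margulis--Gabber--Galil graph has this property \cite{hlw}. We fix
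$d$ throughout.

\section{Affine Networks and Monotone Depth}
\label{sec-main}

\subsection{Networks with Assumed Parameters}
\label{sec-param}

The construction depends on an integer $k\ge2$, the number of scales used by
the adversary. For $0\le i\le k$ we set
\[
\begin{array}{l@{\qquad}l@{\qquad}l}
b=2(kd+1), & g=(2b)^k, & L_0=32g^2,\\[2pt]
L_i=(g/2)^iL_0, & M_i=g^i(L_0+1), & s=(d+1)M_k,\\[2pt]
R_0=s+1, & R_i=gL_{i-1}R_{i-1}\ \ (i\ge1), & h=R_k,\\[2pt]
W=(24ks)^2, & V=(h+1)W, & \lambda=\lceil\log(4V^3)\rceil,\\[2pt]
\ell=2\lambda(L_0+3), & q=2^\ell. &
\end{array}
\]
At scale $i$ the adversary will withstand $L_i$ moves, at total cost $M_i$,
using $R_i$ levels of the network. From the definitions we read off
\begin{equation}
\label{eq-growth}
\log L_k=\Theta(k^2\log k),\qquad \log V=O(k^3\log k),\qquad
\log\ell=\Theta(k\log k).
\end{equation}

The \emph{network} has $V$ \emph{nodes}, arranged in \emph{levels}
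$0,\dots,h$ of $W$ nodes each. A node $v$ on a level $j\ge1$ has a list $N(v)$
of $d$ \emph{inputs} on level $j-1$, given by the expander of
Sect.~\ref{sec-tools}. Nodes on level~0 have no inputs. For a set $S$ of nodes,
$N(S)$ is the set of their inputs and $\overline S=S\cup N(S)$. Applying
expansion level by level gives the only property of the network that the lower
bound needs.

\begin{proposition}
\label{prop-expand}
If $S$ is a set of at most $(k+1)s$ nodes on levels $\ge1$, then
$|N(S)|\ge12|S|$.
\end{proposition}

\subsection{The Function and Its Search Problem}

Let $\F$ be the field with $q$ elements and let $H\subseteq\F$ be the
complement of an additive subgroup of index~2. Fix a node $\rho$ on level $h$.
An \emph{entry} of a node $v$ is a triple $(v,\mathbf y,z)$, where $\mathbf y$
is a tuple over $\F$ with one component for each input of $v$, and $z\in\F$.
We take the entries as Boolean variables and identify an assignment with the
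set of its true entries. The number $n_k$ of variables satisfies
$\log n_k=\Theta(\ell)$.

\begin{definition}
\label{def-f}
For a set $x$ of entries, $f_k(x)=1$ iff one of the following holds.
\begin{enumerate}
\item For some node $v$ there is no affine map $t$ with $t(\mathbf y)=z$ for
all $(v,\mathbf y,z)\in x$.
\item There are values $a_v\in\F$ for all nodes $v$ such that $a_\rho\in H$ and
$(v,a_{N(v)},a_v)\in x$ for all $v$.
\end{enumerate}
\end{definition}

Both conditions are monotone in $x$. A \emph{row} $a$ assigns an element of
$\F$ to each node. A \emph{column} $T$ assigns to each node $v$ an affine map
$T_v:\F^d\to\F$, or a constant if $v$ is on level~0. The pair $(a,T)$
\emph{satisfies} $v$ if $T_v(a_{N(v)})=a_v$, and otherwise \emph{violates} it.
For each $T$ there is exactly one row, $\val_T$, with which it satisfies all
nodes.

\begin{definition}
In the problem $\Viol_k$, Alice has a row $a$ with $a_\rho\in H$ and Bob has a
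column $T$ with $\val_T(\rho)\notin H$. They have to output a violated node.
\end{definition}

Alice can form the set $x_a$ of all entries $(v,a_{N(v)},a_v)$, and Bob can
form the set $x_T$ of all entries $(v,\mathbf y,T_v(\mathbf y))$. Then
$f_k(x_a)=1$ and $f_k(x_T)=0$, and every entry in $x_a\setminus x_T$ belongs to
a violated node.

\subsection{Results on Monotone Depth}

For arbitrary $n$, let $f^{(n)}$ be $f_k$ applied to the first $n_k$ of $n$
variables, where $k$ is the largest index with $n_k\le n$. If there is no such
index, $f^{(n)}$ is constantly~0.

\begin{theorem}[Separation]
\label{thm-main}
The family $(f^{(n)})$ has logspace-uniform monotone circuits of polynomial
size and logspace-uniform $\cc{NC}^1$ circuits. Every monotone circuit for
$f^{(n)}$ has depth $(\log n)^{\Omega(\log\log n/\log\log\log n)}$. In
particular, $\cc{mP}\cap\cc{NC}^1\not\subseteq\cc{mNC}$.
\end{theorem}

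The upper bounds are shown in App.~\ref{app-upper}. By \eqref{eq-growth}, for
$n_k\le n<n_{k+1}$ we have $\log\log n=\Theta(k\log k)$ and hence
$L_k=(\log n)^{\Omega(\log\log n/\log\log\log n)}$. So the lower bound follows
from Sect.~\ref{sec-tools} and the next theorem.

\begin{theorem}[Communication]
\label{thm-cc}
Every deterministic protocol for $\Viol_k$ communicates at least $L_k$ bits on
some input.
\end{theorem}

\subsection{Proving the Lower Bound -- Good States}
\label{sec-proving}

A \emph{state} is a distribution $\pi$ on pairs $(a,T)$, with marginals
$\pi_\row$ and $\pi_\col$. It has its \emph{violations on level $j$} if the
pairs in its support violate only nodes on level $j$. A state $\pi'$
\emph{follows $\pi$ at cost $c$} if $\pi'_\row\le2^{\lambda c}\pi_\row$ and
$\pi'_\col\le2^{\lambda c}\pi_\col$. Costs add up along a sequence of states.
A following state may contain new pairs, but it contains no new rows and no new
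columns. A \emph{step} conditions a state on a rectangle of probability at
least $2^{-\lambda}$. It has cost~1.

\begin{definition}
Let $I$ be an interval of levels. In the \emph{$I$-game}, Prover changes the
current state by steps. After each step Adversary may reply by passing to a
following state. Prover declares one of her steps to be the \emph{last} and
with it names a set $J^*$ of at most $s$ nodes. Adversary \emph{wins} if his
reply to the last step has cost~1 and yields a state that has its violations on
a level $j\in I$ containing no node of $J^*$.
\end{definition}

We next describe the states from which Adversary can win. For a set $J$ of
nodes and a level $j$ let
\[
A(J,j)=\overline J\cup\{\text{nodes on levels}<j\},\qquad
B(J,j)=J\cup\{\text{nodes on levels}\le j\}.
\]
When the violations are moved to level $j$, rows will be kept unchanged on
$A(J,j)$ and columns on $B(J,j)$. Elsewhere they need to be unpredictable. We
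measure this with thresholds that become stricter as the scale $i$ grows:
\[
\alpha_i=5+i/k,\qquad \beta_i=1/(4b^i).
\]

\begin{definition}
An \emph{$i$-probe} for $(J,I)$ is a triple $(j,j',S)$, where $j\le j'$ are
levels in $I$ and $S$ is a set of at most $(i+1)s$ nodes on levels $>j$ that is
disjoint from $J$. A row $a$ \emph{passes} it with respect to a distribution
$P$ if
\begin{equation}
\label{eq-row}
P\bigl(a;A(J\cup S,j')\mid A(J,j)\bigr)\;\le\;q^{-m-\alpha_i|S|+1/k},
\end{equation}
where $m$ is the number of nodes outside $\overline{J\cup S}$ on levels in
$[j,j')$. A column $T$ \emph{passes} it with respect to a distribution $Q$ if
\begin{equation}
\label{eq-col}
Q\bigl(T;B(J\cup S,j')\mid B(J,j)\bigr)\;\le\;q^{-(d+1)m'+\beta_i(|S|+1)},
\end{equation}
where $m'=|B(J\cup S,j')\setminus B(J,j)|$. Otherwise the row or column
\emph{fails} the probe.
\end{definition}

A row or column that passes all $i$-probes for $(J,I)$ also passes all
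$(i-1)$-probes for $(J,I')$ with $I'\subseteq I$.

\begin{definition}
A state $\pi$ is \emph{$i$-good} for $(J,I)$ if the following holds.
\begin{itemize}
\item[(G1)] Each pair in its support satisfies all nodes in $J$ and all nodes
on levels $\le\max I$.
\item[(G2)] There are distributions $P,Q$ with $\pi_\row\le2^{2\lambda}P$ and
$\pi_\col\le2^{2\lambda}Q$ such that all rows and columns occurring in $\pi$
pass all $i$-probes for $(J,I)$ with respect to $P$ and $Q$.
\item[(G3)] Both marginals are at most $2^{\lambda(s-M_i)}$ times the uniform
distribution.
\item[(G4)] $|I|=R_i$ and $|J|\le L_k-L_i$.
\end{itemize}
\end{definition}

The following lemma, proven in Sect.~\ref{sec-convert}, is the only place where
new pairs are formed.

\begin{lemma}[Level Conversion]
\label{lem-convert}
Let $\pi$ be $0$-good for $(J,I)$, let $\pi'$ arise from $\pi$ by at most $L_0$
steps, and let $j\in I$. Then there is a state that follows $\pi'$ at cost~1
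and has its violations on level $j$.
\end{lemma}

\begin{lemma}
\label{lem-game}
Let $0\le i\le k$ and let the initial state be $i$-good for $(J,I)$. Then
Adversary has a strategy that wins the $I$-game whenever Prover makes at most
$L_i$ steps, the last one included. The total cost of the moves of both players
is at most $M_i$.
\end{lemma}

\begin{figure}[t]
\centering\small
\fbox{\begin{minipage}{0.95\textwidth}
\textsc{Input:} A running inner game, the set $J_0=J$, and the lowest level
$j_0$ of the next segment.

\smallskip
\textsc{Method:} For $t=1,2,\dots$ do the following. After every step, let the
inner strategy reply.
\begin{enumerate}
\item Let $P_t,Q_t$ be the marginals of the current state. Consider the
$(i-1)$-probes for $(J_{t-1},[j_{t-1},j_{t-1}+R_{i-1}))$, with respect to $P_t$
and $Q_t$.
\item \emph{Stop.} If with probability at least $1/2$ both the row and the
column pass all these probes, condition on this rectangle. Declare the step to
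be the last, name $J_{t-1}$, and exit.
\item \emph{Select.} Otherwise one side, say the row, fails some probe with
probability at least $1/4$. Assign to each failing row one probe that it fails.
Among the assigned probes $(j,j',S)$ select a most probable value
$(u_t,j_t,\sigma)$ of $(j,j',|S|)$.
\item \emph{Announce.} In one step, condition on the row having an assigned
probe with this value. In $\sigma$ further steps, fix the elements of $S$ in
increasing order, each to a value that is most probable in the then current
state. Call the resulting set $S_t$ and let $J_t=J_{t-1}\cup S_t$.
\end{enumerate}
\textsc{Output:} At the exit, the set $J_{t-1}$ and the interval
$[j_{t-1},j_{t-1}+R_{i-1})$.
\end{minipage}}
\caption{The \emph{refresh} procedure at scale $i$. Items 3 and~4 apply in the
same way if the failing side is the column.}
\label{fig-refresh}
\end{figure}

\begin{proof}
By induction on $i$.

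\smallskip
\textit{Base case $i=0$.} Adversary waits for the last step. Since
$|I|=s+1>|J^*|$, some $j\in I$ contains no node of $J^*$, and he applies
Lemma~\ref{lem-convert}. The total cost is at most $L_0+1=M_0$.

\smallskip
\textit{Induction step.} Write $L=L_{i-1}$ and let $P,Q$ be as in (G2). Divide
$I$ into $g$ \emph{segments} of $LR_{i-1}$ levels, numbered from the top.
Divide Prover's steps into \emph{phases} of $L/2$ steps. As $L_i=gL/2$, her
last step occurs in one of the first $g$ phases.

Phase $p$ will begin in a state that is $(i-1)$-good for some pair
$(J^{(p)},I^{(p)})$, with $I^{(p)}$ inside segment $p$. For $p=1$ we take $J$
and the top $R_{i-1}$ levels of $I$. During phase $p$, Adversary runs an
\emph{inner} $I^{(p)}$-game, in which he forwards Prover's steps and copies the
replies of the strategy given by the induction hypothesis. If the phase
contains Prover's last step, he forwards it together with $J^*$ and wins.

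Otherwise $p<g$. He then takes over the role of Prover in the inner game and
runs the procedure of Fig.~\ref{fig-refresh} on segment $p+1$. All of this
counts as part of his reply to the final step of the phase. The conditionings
of the procedure are legal steps, since each has probability at least
$1/(4V^3)\ge2^{-\lambda}$. Round $t$ takes $|S_t|+1$ steps. We show below:
\begin{equation}
\label{eq-short}
\text{for every round $\tau$ that does not exit,}\qquad
\Sigma:=\sum_{t\le\tau}(|S_t|+1)\;\le\;L/4.
\end{equation}

Given \eqref{eq-short}, the procedure exits, and the inner game has at most
$L/2+L/4+1\le L$ steps. So each phase costs at most $M_{i-1}$, and the total
cost is at most $gM_{i-1}=M_i$. Let $(J^{(p+1)},I^{(p+1)})$ be the output. Each
round raises $j_t$ by less than $R_{i-1}$, so $I^{(p+1)}$ lies inside segment
$p+1$. Also
\[
|J^{(p+1)}|\le L_k-L_i+L/4\le L_k-L_{i-1}\le s.
\]
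This gives (G4) and shows that naming $J^{(p+1)}$ is legal. The inner strategy
wins, so the resulting state has its violations on a level of segment $p$ that
contains no node of $J^{(p+1)}$. This gives (G1). Condition (G2) holds with the
marginals $P_t,Q_t$ of the exit round, because the last step and the reply to
it cost~1 each. Condition (G3) holds because the cost so far is at most
$pM_{i-1}\le M_i-M_{i-1}$. Thus phase $p+1$ begins as required.

\smallskip
\textit{Proof of \eqref{eq-short}.} We use induction on $\tau$. Consider the
moment in round $\tau$ when $(u_\tau,j_\tau,\sigma)$ has been selected but not
announced. By \eqref{eq-short} for the earlier rounds, the inner game has had
fewer than $L$ steps, so the cost so far is at most $M_i$. The value of
$\Sigma$ depends on the last set only through its size $\sigma$. We may thus
take for $S_\tau$ any set of that size, and we choose one for which the
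assigned probe is $(u_\tau,j_\tau,S_\tau)$ with probability at least
$2^{-\lambda}V^{-\sigma}\ge2^{-\lambda(\sigma+1)}$. Let $X$ and $Y$ be the sets
of rows and of columns that occur in the current state together with this
event. By (G2),
\begin{equation}
\label{eq-mass}
P(X),\,Q(Y)\;\ge\;q^{-\delta},\qquad\text{where }
\delta=\lambda(M_i+\sigma+3)/\ell .
\end{equation}

Call $t\le\tau$ a \emph{row round} or a \emph{column round} according to the
failing side. Let $\Sigma_\row$ and $\Sigma_\col$ be the corresponding parts of
the sum $\Sigma$. No move introduces new rows or columns. Hence every row in
$X$ fails $(u_t,j_t,S_t)$ with respect to $P_t$ for each row round $t$, and
likewise for $Y$ and the column rounds. On the other hand, let $S$ be the
disjoint union of $S_1,\dots,S_\tau$. It has at most $L/4+is\le(i+1)s$
elements, so $(j_0,j_\tau,S)$ is an $i$-probe for $(J,I)$. All members of $X$
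and $Y$ pass this probe with respect to $P$ and $Q$. We play the two facts
against each other by counting.

Let $m_t$ be the number of nodes outside $\overline{J_t}$ on levels in
$[j_{t-1},j_t)$. We have $j_{t-1}\le u_t\le j_t$, and $\overline{S_t}$ lies on
levels $\ge u_t$. Therefore $\sum_tm_t$ is the number $m$ in \eqref{eq-row} for
the probe $(j_0,j_\tau,S)$. Fix the values of a row on $A(J_{t-1},j_{t-1})$.
The number of their extensions to $A(J_t,j_t)$ that occur in $X$ is at most
\[
q^{m_t+(d+1)|S_t|}\ \text{ in a column round},\qquad
q^{m_t+\alpha_{i-1}|S_t|-1/k}\ \text{ in a row round}.
\]
The first bound counts all possibilities. For the second, count all
possibilities on the levels in $[j_{t-1},u_t)$. This fixes the values on
$A(J_{t-1},u_t)$. Each further extension that occurs in $X$ fails
\eqref{eq-row} for $P_t$, so their number is below the reciprocal of the
threshold there.

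We multiply these bounds over $t$ and apply \eqref{eq-row} for $P$ to each of
the resulting extensions. Since $\alpha_i-\alpha_{i-1}=1/k$, we obtain
\[
P(X)\;\le\;q^{\,1/k-\Sigma_\row/k+d\,\Sigma_\col}.
\]
For columns we count in the same way along the sets $B(J_t,j_t)$. Each new node
has $q^{d+1}$ possible maps, and a column round saves the factor
$q^{\beta_{i-1}(|S_t|+1)}$. With \eqref{eq-col} for $Q$ we obtain
\[
Q(Y)\;\le\;q^{-\beta_{i-1}\Sigma_\col+\beta_i(\Sigma+1)}.
\]
Put $\xi=\delta+1$. By \eqref{eq-mass} and $\beta_{i-1}=b\beta_i$,
\[
\Sigma_\row\le k\xi+kd\,\Sigma_\col,\qquad
\Sigma_\col\le(\xi/\beta_i+\Sigma)/b .
\]
As $kd+1=b/2$, it follows that $\Sigma\le k\xi+\xi/(2\beta_i)+\Sigma/2$, and
thus $\Sigma\le8b^i\xi$. From $\ell=2\lambda(L_0+3)$,
$M_i+2\le g^i(L_0+3)$ and $\sigma+1\le\Sigma$ we get
$\xi\le g^i+\Sigma/(2L_0)$. Since $L_0\ge8b^i$ and $g\ge(2b)^i$, we conclude
\[
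\Sigma\;\le\;16(bg)^i\;\le\;16\,g^{i+1}/2^i\;=\;L/4.
\]
This proves \eqref{eq-short} and the lemma. \qed
\end{proof}

It remains to supply a good initial state and to let Prover follow a protocol.

\begin{proof}[Theorem~\ref{thm-cc}]
Choose $T$ uniformly among the columns with $\val_T(\rho)\notin H$. Obtain $a$
from $\val_T$ by adding a fixed element of $H$ to the value at $\rho$. The
resulting state $\pi$ consists of inputs of $\Viol_k$ that violate only $\rho$.
For a uniform column, $\val_T$ is a uniform row, because the constant terms of
the maps $T_v$ are independent and uniform. So both marginals of $\pi$ are at
most twice the uniform distribution.

Let $P$ and $Q$ be uniform, $J=\emptyset$ and $I=[0,h)$. Every column passes
every $k$-probe. For a row, the left side of \eqref{eq-row} is
$q^{-m-|\overline S|}$, and $|\overline S|\ge12|S|\ge\alpha_k|S|$ by
Prop.~\ref{prop-expand}. Hence $\pi$ is $k$-good for $(\emptyset,I)$.

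Suppose a protocol solves $\Viol_k$ with fewer than $L_k$ bits. Prover walks
down the protocol tree, at each vertex conditioning on the more probable child.
Replies introduce no new rows or columns, so the state stays inside the
rectangle of the current vertex. At a leaf with output $v$ she makes a trivial
last step and names $\{v\}$. By Lemma~\ref{lem-game}, Adversary's reply
consists of pairs that reach this leaf and satisfy $v$. The protocol is wrong
on them. \qed
\end{proof}

\section{Datalog without Polynomial Fringe}
\label{sec-datalog}

A Datalog program is a finite set of function-free definite Horn rules. It
defines the Boolean query whether the atom $\mathit{Goal}$ is derivable from a
given database. Programs are \emph{equivalent} if they define the same query. A
program \emph{converges in $r(n)$ rounds} if, on databases with $n$ elements,
each derivable fact has a derivation tree of height at most $r(n)$. It has the
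\emph{polynomial fringe property} if each derivable fact has a derivation tree
with polynomially many leaves \cite{uvg}.

\begin{theorem}[Datalog]
\label{thm-datalog}
There is a Datalog program $\Pi$, without negation, inequality or built-in
order, whose query is in $\cc{NL}$ and for which the following holds. No
program equivalent to $\Pi$ has the polynomial fringe property. Each program
equivalent to $\Pi$ needs $(\log n)^{\Omega(\log\log n/\log\log\log n)}$
rounds.
\end{theorem}

\begin{proof}
\textit{The program.} Represent $x\in\{0,1\}^n$ as the database on
$\{0,\dots,n-1\}$ with the relations $\mathit{First}$, $\mathit{Succ}$,
$\mathit{Last}$ and $\mathit{Bit}=\{i\mid x_i=1\}$. On such \emph{string
databases}, Datalog defines from the first three relations every relation that
is computable from $n$ in time polynomial in $n$ \cite{papa,ahv}. In particular
it defines the uniform monotone circuit for $f^{(n)}$, with gates coded as
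tuples. Adding rules that evaluate input gates, $\land$ and $\lor$ yields a
program $\Pi_0$ that computes $f^{(n)}$ on string databases.

To control the behavior on other databases we use a derived equivalence
relation, in the manner of \cite{fv}. Let $\Pi$ contain the rules
\[
\begin{array}{l}
\mathit{Eq}(x,y)\leftarrow\mathit{First}(x),\mathit{First}(y).\\
\mathit{Eq}(x',y')\leftarrow\mathit{Eq}(x,y),\mathit{Succ}(x,x'),\mathit{Succ}(y,y').\\
\mathit{Nx}(x,y)\leftarrow\mathit{Eq}(x,u),\mathit{Succ}(u,w),\mathit{Eq}(w,y).\\
\mathit{Le}(x,y)\leftarrow\mathit{Eq}(x,y).\qquad
\mathit{Le}(x,z)\leftarrow\mathit{Nx}(x,y),\mathit{Le}(y,z).\\
\mathit{Goal}\leftarrow\mathit{Nx}(x,y),\mathit{Le}(y,x).\qquad
\mathit{Goal}\leftarrow\mathit{Goal}'(z),\mathit{Last}(z).\\[3pt]
\mathit{First}'(x,z)\leftarrow\mathit{First}(x),\mathit{Le}(x,z).\qquad
\mathit{Succ}'(x,y,z)\leftarrow\mathit{Nx}(x,y),\mathit{Le}(y,z).\\
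\mathit{Last}'(x,z)\leftarrow\mathit{Eq}(x,z).\qquad
\mathit{Bit}'(x,z)\leftarrow\mathit{Eq}(x,y),\mathit{Bit}(y),\mathit{Le}(x,z).
\end{array}
\]
It also contains the rules of $\Pi_0$, with each predicate primed and given the
additional argument $z$.

\smallskip
\textit{The query is in $\cc{NL}$.} Let $D_i$ be the set of endpoints of
$\mathit{Succ}$-walks of length $i$ that start in $\mathit{First}$. Then
$\mathit{Eq}$ is the union of the sets $D_i\times D_i$. If two of the $D_i$
intersect, the first rule for $\mathit{Goal}$ applies. In that case two of them
with indices at most the number of elements intersect.

Otherwise $\mathit{Nx}$ is the union of the sets $D_i\times D_{i+1}$, and that
rule does not apply. For $z\in D_{n-1}$, the primed relations with last
argument $z$ then form a database that is homomorphically equivalent to a
string database of length $n$. Its $i$-th bit is 1 iff $D_i$ meets
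$\mathit{Bit}$. Datalog queries are preserved under homomorphisms, so
$\mathit{Goal}'(z)$ is derived iff $f^{(n)}$ accepts this string. For $z$ in no
$D_i$, the primed relations are empty.

Membership in $D_i$ is in $\cc{NL}$, and $(f^{(n)})$ is computable in
logarithmic space. Hence the query is in $\cc{L}^{\cc{NL}}=\cc{NL}$. On string
databases it is $f^{(n)}$.

\smallskip
\textit{The lower bounds.} Let $\Pi'$ be equivalent to $\Pi$. To solve
$\Viol_k$, the players form the string databases of $x_a$ and $x_T$, padded to
length $n$. Alice takes a derivation tree of $\mathit{Goal}$ under $\Pi'$. Its
root is not derivable from Bob's database. She names the children of the
current fact with $O(\log n)$ bits, and Bob selects one that he cannot derive.
They end at a fact in her database but not in his. It is a $\mathit{Bit}$ fact
and identifies a violated node. With $r(n)$ rounds this takes $O(r(n)\log n)$
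bits, and Theorem~\ref{thm-cc} gives the bound on $r(n)$.

If $\Pi'$ has the polynomial fringe property, Alice can take a tree with
polynomially many leaves and no fact repeated on a branch. It has polynomial
size. She names a fact whose subtree holds a constant fraction of the tree,
bounded away from~1. If Bob can derive the fact, she turns it into a leaf.
Otherwise she keeps only its subtree. The root remains underivable for Bob,
while all new leaves are derivable for him. After $O(\log n)$ repetitions the
tree has constant size and they finish as before. This takes $O(\log^2n)$ bits,
contradicting Theorem~\ref{thm-cc}. \qed
\end{proof}

The argument for the lower bounds is unchanged if $\Pi'$ may use inequality, an
order, or other built-in relations.

\section{Obtaining States with Violations on a Given Level}
\label{sec-convert}

We now prove Lemma~\ref{lem-convert}. We first show that unpredictable rows and
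columns can be combined into at least one pair that satisfies the upper part of
the network. A matching argument then turns single pairs into a state.

\begin{lemma}
\label{lem-pair}
Let $j$ be a level, let $J$ be a set of nodes with $|\overline J|\le s$, and
let $\Gamma$ be the set of nodes outside $B(J,j)$. Let $X$ be the set of all
rows with given values on $A(J,j)$, and $Y$ the set of all columns with given
maps on $B(J,j)$. Let $P$ and $Q$ be distributions on $X$ and $Y$ that are at
most $q^s$ times the respective uniform distribution. Assume that for every
nonempty $S\subseteq\Gamma$ with $|S|\le s$,
\begin{enumerate}
\item each value of $a_{\overline S}$ has probability at most $q^{-4|S|}$
under $P$, and
\item each value of $T_S$ has probability at most $q^{-d|S|}$ under $Q$.
\end{enumerate}
Then there are $a$ in the support of $P$ and $T$ in the support of $Q$ such
that $(a,T)$ satisfies all nodes in $\Gamma$.
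\end{lemma}

\begin{proof}
We use $V\le q^{1/8}$ and $q\ge2^{12}$, which hold by Sect.~\ref{sec-param}.
For $v\in\Gamma$ let $\eta_v(a,T)$ be $q-1$ if $(a,T)$ satisfies $v$, and $-1$
otherwise. For $S\subseteq\Gamma$ let
$\varphi_S(T)=\E_{a\sim P}\prod_{v\in S}\eta_v(a,T)$. The product
$\prod_{v\in\Gamma}(1+\eta_v)$ vanishes unless all of $\Gamma$ is satisfied.
So it suffices to show that
\begin{equation}
\label{eq-sum}
\E_{a\sim P,\,T\sim Q}\prod_{v\in\Gamma}(1+\eta_v)
\;=\;1+\sum_{1\le|S|\le s}\E_Q\,\varphi_S+\E_Q\,\psi
\end{equation}
is positive, where $\psi=\sum_{|S|>s}\varphi_S$.

Let $\|\cdot\|$ be the $L^2$-norm for the uniform distribution on $Y$. Under
this distribution the maps $T_v$ with $v\in\Gamma$ are independent, and the
values of $T_v$ at two distinct points are independent and uniform. Hence each
$\eta_v(a,\cdot)$ has mean~0, and the $\varphi_S$ are pairwise orthogonal. For
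two rows $a,a'$ let $Z$ be the set of nodes on levels $\ge j$ where they agree,
and let $G=\{v\in\Gamma\mid N(v)\subseteq Z\}$. Then
\[
\kappa_v:=\E_T\,\eta_v(a,T)\,\eta_v(a',T)=
\begin{cases}
q-1&\text{if }v\in G\cap Z,\\
-1&\text{if }v\in G\setminus Z,\\
0&\text{if }v\notin G,
\end{cases}
\]
and $\|\varphi_S\|^2=\E_{a,a'\sim P}\prod_{v\in S}\kappa_v$.

\smallskip
\textit{Small sets.} Let $1\le|S|\le s$. By assumption~1, each value of
$a_{N(S)}$ has probability at most $q^{-3|S|}$. Hence
\[
\|\varphi_S\|^2\le q^{|S|}\Pr[\,a_{N(S)}=a'_{N(S)}\,]\le q^{-2|S|}.
\]
The function $\varphi_S$ depends only on $T_S$. By assumption~2, the law of
$T_S$ under $Q$ is at most $q^{|S|}$ times uniform. By the Cauchy--Schwarz
inequality, $|\E_Q\,\varphi_S|\le q^{-|S|/2}$. The sum over small sets in
\eqref{eq-sum} is thus at most $\sum_{t\ge1}(V/\sqrt q)^t\le1/3$ in absolute
value.

\smallskip
\textit{Large sets.} By orthogonality $\|\psi\|^2=\E_{a,a'\sim P}\,\kappa$,
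where $\kappa=\sum_{|S|>s}\prod_{v\in S}\kappa_v$. We have $\kappa=0$ unless
$|G|>s$. Subtracting the small sets from the sum over all sets gives
\[
|\kappa|\;\le\;(Vq)^s+\prod_{v\in\Gamma}(1+\kappa_v).
\]
The product is $q^{|G|}$ if $G\subseteq Z$, and 0 otherwise. We bound the
contributions of the two terms for $a,a'$ independent and \emph{uniform} on
$X$. Such rows agree on a given set $U$ of nodes on levels $\ge j$ with
probability at most $q^{s-|U|}$, because $|\overline J|\le s$.

If $|G|>s$, then $N(S)\subseteq Z$ for some $S\subseteq\Gamma$ with $|S|=s$. By
Prop.~\ref{prop-expand} this has probability at most $V^sq^{-11s}$. So the
first term contributes at most $q^{-9s}$.

For the second term, note that $G$ is determined by $Z$, and consider a value
of $Z$ with $G\subseteq Z$ and $|G|>s$. It contributes at most
$q^{s-|Z|}q^{|G|}=q^{s-|C|}$, where $C=Z\setminus G$. The set $C$ determines
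$Z$ by induction on levels, since $v\in Z$ iff $v\in C$, or $v\in\Gamma$ and
$N(v)\subseteq Z$. Let $S$ consist of the first $s$ nodes of $G$ in an order by
increasing level. Then $N(S)\subseteq Z$ and $N(S)\cap G\subseteq S$, so
$|C|\ge|N(S)|-s\ge11s$. The second term thus contributes at most
$q^s\sum_{t\ge11s}(V/q)^t\le q^{-8s}$.

Passing from the uniform distributions to $P$ and $Q$ costs a factor $q^s$ for
each of $a$, $a'$ and $T$. Hence
$|\E_Q\,\psi|^2\le q^s\|\psi\|^2\le2q^{-5s}<1/9$, and \eqref{eq-sum} is at
least $1/3$. \qed
\end{proof}

\begin{proof}[Lemma~\ref{lem-convert}]
Let $P,Q$ be as in (G2) for $\pi$. The marginals of $\pi'$ are at most
$2^{\lambda(L_0+2)}$ times $P$ and $Q$, and by (G3) at most $2^{\lambda s}$
times uniform. Partition the rows into \emph{classes} by their values on
$A(J,j)$, and the columns by their maps on $B(J,j)$. Call a row class $X$
\emph{heavy} if $\pi'_\row(X)$ is at least $1/16$ of its probability under $P$
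and at least $1/16$ of its uniform probability. Define heavy column classes in
the same way with $Q$. With probability at least $3/4$, a pair drawn from
$\pi'$ has both classes heavy.

Fix heavy classes $X,Y$ with $\pi'(X\times Y)>0$, and let
$P_X=\pi'_\row(\cdot\mid X)$ and $Q_Y=\pi'_\col(\cdot\mid Y)$. Steps only
shrink the support, so by (G1) some pair in $X\times Y$ satisfies all nodes in
$J$ and all nodes on levels $<j$. This depends only on the classes and hence
holds for all of $X\times Y$.

Consider the nonnegative measures on $X\times Y$ that have marginals at most
$P_X$ and $Q_Y$ and are supported on pairs violating only nodes on level $j$.
Let $\mu_{XY}$ be one of maximal total mass. We claim that this mass is at
least $1/2$. Otherwise subtract its marginals from $P_X$ and $Q_Y$ and
normalize. This gives distributions $P'\le2P_X$ and $Q'\le2Q_Y$. By heaviness
and $32\le2^\lambda$,
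\[
P'\le2^{\lambda(L_0+3)}P(\cdot\mid X)=q^{1/2}P(\cdot\mid X),\qquad
Q'\le q^{1/2}Q(\cdot\mid Y).
\]
In the same way, $P'$ and $Q'$ are at most $2^{\lambda(s+1)}\le q^s$ times
uniform on $X$ and $Y$.

Let $S$ be a nonempty set of at most $s$ nodes outside $B(J,j)$. All rows and
columns in the supports of $P'$ and $Q'$ pass the $0$-probe $(j,j,S)$. So under
$P'$ each value of $a_{\overline S}$ has probability at most
$q^{1/2-5|S|+1/k}\le q^{-4|S|}$. Under $Q'$ each value of $T_S$ has probability
at most $q^{1/2-(d+1)|S|+(|S|+1)/4}\le q^{-d|S|}$. Moreover
$|\overline J|\le(d+1)L_k\le s$. Lemma~\ref{lem-pair} now yields a pair in the
supports of $P'$ and $Q'$ that violates only nodes on level $j$. We could add
some mass on this pair to $\mu_{XY}$, contradicting maximality.

Finally, sum $\pi'(X\times Y)\,\mu_{XY}$ over all heavy $X,Y$. The resulting
measure has marginals at most $\pi'_\row$ and $\pi'_\col$, and total mass at
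least $3/8$. After normalization it is the required state. \qed
\end{proof}

\section{Conclusion}
\label{sec-conclusion}

The closest earlier results separate $\cc{mNC}$ from one of the two classes
$\cc{mP}$ and $\cc{NC}$. Raz and McKenzie \cite{rm} show
$\cc{mNC}\ne\cc{mP}$, with stronger bounds in \cite{gp,simple} and size--depth
tradeoffs in \cite{super}. Scaled down so as to lie in $\cc{NC}$, their
functions separate the levels of the monotone $\cc{NC}$ hierarchy, but then
they lie in $\cc{mNC}$ themselves. The same is true of connectivity, whose
monotone depth is $\Theta(\log^2n)$ \cite{kw}. Matching needs polynomial
monotone depth \cite{rw}, and so do odd factor and linear equations modulo~2,
but none of the three is in $\cc{mP}$ \cite{gkrs,matching}. Cavalar and
Oliveira \cite{co} give, for each constant $c$, a monotone function in
$\cc{AC}^0$ of monotone depth $\Omega(\log^cn)$. This is again a
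polylogarithmic bound.

For Datalog, the polynomial fringe property and its limits were studied for
chain programs in \cite{uvg,ap}, and recently over semirings in \cite{fkr}.
Afrati and Cosmadakis \cite{ac} give queries in $\cc{NC}^2$ that need nonlinear
rules. Transferring monotone circuit lower bounds to Datalog goes back to
\cite{acy}.

Several ingredients of our proof have predecessors. Keeping the two inputs
equal below a movable point of divergence is the idea of Grigni and Sipser's
lower bound for the fork game \cite{gs}. Probes are a variant of the blockwise
density used in lifting theorems \cite{junta,gpw}. Enlarging $J$ until the rest
is well behaved resembles the closure operation on expanders \cite{ar}. The
second moment computation in Lemma~\ref{lem-pair} extends that of the leftover
hash lemma \cite{ill}. What we add is the re-pairing under control of the
marginals, and the recursion in which the announcement of a larger set $J$ is
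treated as communication on the next smaller scale.

As with lifting by equality gadgets \cite{lm,simple}, the lower bound is
specific to deterministic protocols. With shared randomness the players can
compare levels of $a$ and $\val_T$ by hashing and find a violated node by
binary search, with $(\log V)^{O(1)}$ bits.

Our bound is only slightly more than polylogarithmic. The thresholds $\beta_i$
shrink by the factor $b$ from one scale to the next, which allows only about
$\log\ell/\log\log\ell$ scales. It remains open whether a function in
$\cc{mP}\cap\cc{NC}$ can require monotone depth $n^{\Omega(1)}$. Affine
networks of polynomial width and height are a natural candidate. It is also
open whether $\cc{NC}^1$ can be replaced by $\cc{AC}^0$ in
Theorem~\ref{thm-main}.

\begin{thebibliography}{99}

\bibitem{ahv} Abiteboul, S., Hull, R., Vianu, V.: Foundations of Databases.
Addison-Wesley (1995)

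\bibitem{ac} Afrati, F., Cosmadakis, S.S.: Expressiveness of restricted
recursive queries. In: STOC (1989)

\bibitem{acy} Afrati, F., Cosmadakis, S.S., Yannakakis, M.: On Datalog vs.
polynomial time. J. Comput. Syst. Sci. \textbf{51}(2) (1995)

\bibitem{ap} Afrati, F., Papadimitriou, C.H.: The parallel complexity of simple
logic programs. J. ACM \textbf{40}(4), 891--916 (1993)

\bibitem{ar} Alekhnovich, M., Razborov, A.A.: Lower bounds for polynomial
calculus: non-binomial case. In: FOCS (2001)

\bibitem{matching} Cavalar, B., G\"o\"os, M., Riazanov, A., Sofronova, A.,
Sokolov, D.: Monotone circuit complexity of matching. arXiv:2507.16105 (2025)

\bibitem{co} Cavalar, B.P., Oliveira, I.C.: Constant-depth circuits vs.
monotone circuits. arXiv:2305.06821 (2023)

\bibitem{fkr} Fan, A.Z., Koutris, P., Roy, S.: Circuits and formulas for
Datalog over semirings. arXiv:2504.08914 (2025)

\bibitem{fv} Feder, T., Vardi, M.Y.: The computational structure of monotone
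monadic SNP and constraint satisfaction: a study through Datalog and group
theory. SIAM J. Comput. \textbf{28}(1) (1998)

\bibitem{gkrs} G\"o\"os, M., Kamath, P., Robere, R., Sokolov, D.: Adventures in
monotone complexity and TFNP. In: ITCS (2019)

\bibitem{junta} G\"o\"os, M., Lovett, S., Meka, R., Watson, T., Zuckerman, D.:
Rectangles are nonnegative juntas. SIAM J. Comput. \textbf{45}(5) (2016)

\bibitem{super} G\"o\"os, M., Maystre, G., Risse, K., Sokolov, D.:
Supercritical tradeoffs for monotone circuits. arXiv:2411.14268 (2024)

\bibitem{gp} G\"o\"os, M., Pitassi, T.: Communication lower bounds via critical
block sensitivity. arXiv:1311.2355 (2013)

\bibitem{gpw} G\"o\"os, M., Pitassi, T., Watson, T.: Query-to-communication
lifting for BPP. In: FOCS (2017)

\bibitem{gs} Grigni, M., Sipser, M.: Monotone separation of logarithmic space
from logarithmic depth. J. Comput. Syst. Sci. \textbf{50}(3) (1995)

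\bibitem{hlw} Hoory, S., Linial, N., Wigderson, A.: Expander graphs and their
applications. Bull. Amer. Math. Soc. \textbf{43}(4) (2006)

\bibitem{ill} Impagliazzo, R., Levin, L.A., Luby, M.: Pseudo-random generation
from one-way functions. In: STOC (1989)

\bibitem{kw} Karchmer, M., Wigderson, A.: Monotone circuits for connectivity
require super-logarithmic depth. SIAM J. Discrete Math. \textbf{3}(2) (1990)

\bibitem{lm} Loff, B., Mukhopadhyay, S.: Lifting theorems for equality. In:
STACS (2019)

\bibitem{papa} Papadimitriou, C.H.: A note on the expressive power of Prolog.
Bull. EATCS \textbf{26} (1985)

\bibitem{rm} Raz, R., McKenzie, P.: Separation of the monotone NC hierarchy.
Combinatorica \textbf{19}(3) (1999)

\bibitem{rw} Raz, R., Wigderson, A.: Monotone circuits for matching require
linear depth. J. ACM \textbf{39}(3) (1992)

\bibitem{simple} de Rezende, S.F., Meir, O., Nordstr\"om, J., Pitassi, T.,
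Robere, R., Vinyals, M.: Lifting with simple gadgets and applications to
circuit and proof complexity. In: FOCS (2020)

\bibitem{uvg} Ullman, J.D., Van Gelder, A.: Parallel complexity of logical
query programs. Algorithmica \textbf{3} (1988)

\end{thebibliography}

\appendix

\section{Proof of the Upper Bounds in Theorem~\ref{thm-main}}
\label{app-upper}

Here we construct the two circuit families for $f_k$. Write $n=n_k$, and note
that $V\le q\le n$ and $q^{d+1}\le n$.

\paragraph{Monotone Circuits of Polynomial Size.}
The entries of a node impose linear equations on the at most $d+1$ coefficients
of an affine map. An inconsistent system of this kind has an inconsistent
subsystem of at most $d+2$ equations. So condition~1 of Def.~\ref{def-f} is a
monotone DNF $E$ of size $n^{O(1)}$. Writing $x_{v,\mathbf y,z}$ for the
variable of an entry, define by induction on levels
\[
e_{v,z}\;=\;\bigvee_{\mathbf y}\Bigl(x_{v,\mathbf y,z}\land
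\bigwedge_{r}e_{v_r,y_r}\Bigr),
\]
where $v_r$ is the $r$-th input of $v$. If $E$ is false, the tables are
functional, so for each $v$ at most one $e_{v,z}$ is true. Condition~2 then
holds iff every node obtains a value and the value of $\rho$ is in $H$. Hence
\[
f_k\;=\;E\lor\Bigl(\bigwedge_v\bigvee_{z\in\F}e_{v,z}\;\land
\bigvee_{z\in H}e_{\rho,z}\Bigr).
\]

\paragraph{General Circuits of Logarithmic Depth.}
For each node $v$, test in parallel for each of the at most $q^{d+1}$ affine
maps whether it agrees with all entries of $v$ in $x$. If some node has no such
map, accept. Otherwise let $T_v$ be the first such map. This takes depth
$O(\log n)$.

The values of $\val_T$ on each level are given by a product of at most $h+1$
matrices of order $W+1$ over $\F$. Multiplication in $\F$ is a bilinear map
over the two-element field and has depth $O(\log\ell)$. A balanced product tree
therefore computes $\val_T$ in size $(V\ell)^{O(1)}$ and depth
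$O(\log V\cdot(\log V+\log\ell))$. By \eqref{eq-growth} this depth is
$k^{O(1)}=O(\ell)=O(\log n)$.

A row as in condition~2 satisfies all nodes together with $T$, so it can only
be $\val_T$. It remains to test whether $\val_T(\rho)\in H$ and to look up the
$V$ entries of $\val_T$ in $x$, again in depth $O(\log n)$.

The parameters, the network and an irreducible polynomial of degree $\ell$ over
the two-element field can all be computed in space $O(\ell)=O(\log n)$. Both
circuit families are thus logspace-uniform. \qed

\end{document}
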